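# Contractible 2-polyhedra collapse after multiplication by a square

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zeeman conjectured that $K\times I$ is collapsible for every contractible 2-polyhedron $K$. We prove that $K\times I^2$ is always collapsible. The best previous result, due to Cohen in 1975, required $I^6$. Our exponent is optimal unless the stable Andrews–Curtis conjecture is true. We also prove that $K\times I^{n+3}$ is collapsible for every contractible $n$-polyhedron with $n\ge 9$. This replaces Cohen's exponent $2n$ and is within four of the known lower bound.

## 1. Introduction

Polyhedra are compact, maps are piecewise linear (PL), and $I=[0,1]$. A polyhedron $K$ is *$r$-collapsible* if $K\times I^r$ collapses to a point. Let $q(n)$ be the least $r$ such that every contractible polyhedron of dimension at most $n$ is $r$-collapsible. The dunce hat shows that $q(2)\geq 1$, and Zeeman's conjecture [Z] says that $q(2)=1$.

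The best previous results are as follows.

* Cohen [C2] proved that $q(2)\le 6$, and that $q(n)\le 2n$ for $n\ge3$.
* Berstein, Cohen and Connelly [BCC] proved that $q(n)\ge n-1$ for $n\ge3$.
* Kreher and Metzler [KM] proved that a contractible $n$-polyhedron $K$ expands to a 1-collapsible $n$-polyhedron if $n\geq 3$, or if $n=2$ and $K$ 3-deforms to a point.
* Dynnikov [D], building on Gillman–Rolfsen [GR], Matveev [M] and Perelman [MT], proved that $q(2)=1$ is equivalent to the stable Andrews–Curtis conjecture. He raises the question of the value of $q(2)$ and quotes Cohen's bound $6$.

We prove two new theorems.

**Theorem A.** *For every contractible 2-polyhedron $K$, the product $K\times I^2$ is collapsible.*

Together with Dynnikov's equivalence this gives:

**Corollary.** *If the stable Andrews–Curtis conjecture is true, then $q(2)=1$. If it is false, then $q(2)=2$.*

We do not decide which case holds. Any lowering of the exponent in Theorem A would prove the stable Andrews–Curtis conjecture, which is widely expected to be false.

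**Theorem B.** *If $K$ is a contractible polyhedron of dimension at most $n$, where $n\ge9$, then $K\times I^{n+3}$ is collapsible. Hence*
$$n-1\le q(n)\le n+3\qquad(n\ge9).$$

The proof of Theorem A has three steps.

1. From a balanced presentation of the trivial group we build a 3-manifold $A$ containing all the Whitney discs needed to simplify $A\times I$ (§3).
2. We embed $A$ in $K'\times I$, for a 2-polyhedron $K'$ that 3-deforms to $K$, and deduce that $K'\times I^2$ is collapsible (§4). The idea of first enlarging $K$ without raising its dimension is that of [KM].
3. We transfer 2-collapsibility from $K'$ to a standard polyhedron. The theorems of Matveev and Dynnikov then finish the proof (§5).

Theorem B is proved in §6, independently of Theorem A.

## 2. Tools

We use standard PL topology and handle theory [RS], including the following facts.

* If $X\searrow X_0$ and $Y_0\subset Y$, then $X\times Y\searrow (X_0\times Y)\cup (X\times Y_0)$.
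* If $X\searrow X_0$ and $X\cap X'\subset X_0$, then $X\cup X'\searrow X_0\cup X'$.
* A collapsible polyhedron collapses to each of its points.
* A ball collapses to each collapsible subpolyhedron of its interior.

The next lemma is essentially due to Cohen [C1, C2].

**Lemma 2.1.** *Let $f:X\to Y$ be a PL surjection.*

(a) *If $X_0\subset X$ is a subpolyhedron and each fibre $F$ of $f$ collapses to $F\cap X_0$, then $X\searrow X_0$.*

(b) *If $Y$ and all fibres of $f$ are collapsible, then $X$ is collapsible.*

*Proof.* (a) Make $f$ simplicial, with $X_0$ a subcomplex. We treat the simplices $\sigma$ of $Y$ in order of decreasing dimension. It suffices to collapse $f^{-1}(\sigma)$ to $f^{-1}(\partial\sigma)\cup(X_0\cap f^{-1}(\sigma))$.

Star $\sigma$ at its barycentre and subdivide $f^{-1}(\sigma)$ compatibly. Let $\lambda:\sigma\to I$ be the simplicial map that is $0$ on $\partial\sigma$ and $1$ at the barycentre. Over the ball $\sigma^-=\lambda^{-1}[\frac12,1]$, the pair $(X,X_0)$ is a product $\sigma^-\times(F,F_0)$. Collapse this product to $(\partial\sigma^-\times F)\cup(\sigma^-\times F_0)$.

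Now let $\tau\not\subset X_0$ be a simplex with $\lambda f(\tau)=I$. Collapse the convex cell $\tau\cap(\lambda f)^{-1}[0,\frac12]$ from its face at level $\frac12$. Doing this for all such $\tau$, in order of decreasing dimension, completes the collapse.

(b) Triangulate so that $f$ is simplicial and $Y$ collapses simplicially. For an elementary collapse $Y_i\searrow Y_{i+1}$ across $\sigma$, choose a simplex $\tilde\sigma$ mapped isomorphically onto $\sigma$. By (a),
$$f^{-1}(Y_i)\searrow f^{-1}(Y_{i+1})\cup\tilde\sigma\searrow f^{-1}(Y_{i+1}).$$
We end with a single fibre, which is collapsible. ∎

A *3-deformation* is a sequence of collapses and expansions through polyhedra of dimension at most 3. For 2-polyhedra, write $K\succeq K'$ if $K$ 3-deforms to $K'$ and, for every $r\ge1$, the $r$-collapsibility of $K'$ implies that of $K$. This relation is transitive.

Let $\Theta$ be the graph with two vertices joined by three edges. A 2-polyhedron is *standard* if it has a cell structure in which interior points of edges have link $\Theta$ and vertices have link the complete graph $\mathcal K_4$. We use the following known results.

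**Theorem 2.2.**

(a) [D, Theorem 1.4] *Let $r\ge1$. If every contractible standard polyhedron is $r$-collapsible, then so is every contractible 2-polyhedron.*

(b) ([GR] with Perelman's theorem; see also [D, Theorem 1.5].) *A contractible standard polyhedron that embeds in a 3-manifold is 1-collapsible.*

(c) *Suppose that $K$ and $S$ are standard, $K$ 3-deforms to $S$, and $K$ embeds in no 3-manifold. Then $K\succeq S$.*

(d) [D, Lemmas 4.4, 4.5] *Suppose that $K'$ is obtained from a 2-polyhedron $K$ by replacing a regular neighbourhood of a collapsible subpolyhedron with the cone on its frontier. Then $K\succeq K'$.*

For (c), Matveev [M] shows that $S$ is obtained from $K$ by his moves $T_1^{\pm1},T_2^{\pm1},T_3^{-1}$. Each of these moves satisfies $\succeq$ by [D, Lemmas 4.4, 4.9, 4.11].

## 3. A 3-manifold containing the Whitney discs

Let $K$ be a contractible 2-polyhedron. It 3-deforms to the complex of a presentation
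$$\langle a_1,\dots,a_m\mid R_1,\dots,R_m\rangle,\qquad m\ge1,$$
of the trivial group. Nielsen moves on the relators and homotopies of attaching maps are realised by 3-deformations [HMS, Chapter I]. The matrix of exponent sums is unimodular, so we may assume that it is the identity. Let $\Gamma$ be the wedge of the circles $a_1,\dots,a_m$.

**Proposition 3.1.** *There exist*

* *a compact oriented 3-manifold $A$ without closed components,*
* *disjoint cylinders $H_j=D^2\times I\subset A$, $1\le j\le m$, with $H_j\cap\partial A=D^2\times\partial I$,*
* *disjoint circles $x_1,\dots,x_m$ in the interior of $A_0=\overline{A\setminus\bigcup H_j}$, and*
* *a map $\varphi:A_0\to\Gamma$,*

*with the following properties.*

(a) *Up to free homotopy, $\varphi$ takes the meridian $\partial D^2\times\frac12$ of $H_j$ to $R_j$, and takes $x_i$ to $a_i$.*

(b) *$A\times I\searrow(A_0\times0)\cup E_1\cup\dots\cup E_m$, where the $E_i$ are disjoint discs with $E_i\cap(A_0\times0)=\partial E_i=x_i\times0$.*

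*Proof.* **Step 1: discs.** Write each $a_i$, in the free group, as a product of conjugates of the $R_j^{\pm1}$. This gives an oriented disc $\Delta_i$ with disjoint interior subdiscs, one for each factor, which we call *sheets*. Each sheet has a label $j$ and a sign $\varepsilon$. The complement $\Delta_i^-$ of the open sheets maps to $\Gamma$, so that $\partial\Delta_i$ reads $a_i$ and the boundary of a sheet reads $R_j^\varepsilon$.

Abelianising shows that the signed number of sheets labelled $j$ in $\Delta_i$ is $\delta_{ij}$. So we can leave out one positive sheet labelled $i$ and group the other sheets of $\Delta_i$ into pairs with equal labels and opposite signs. Join the two sheets of each pair by an arc in $\Delta_i^-$, using disjoint arcs for different pairs.

**Step 2: cylinders.** Take the oriented balls $\Delta_i\times[-1,1]$. Direct the column $s\times[-1,1]$ over a sheet $s$ upwards if $s$ is positive and downwards if it is negative.

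For each $j$, list all the sheets labelled $j$, from all the discs, so that paired sheets are consecutive. Join the exit end of each column to the entry end of the next by a 1-handle, respecting orientations. Call the resulting oriented 3-manifold $U$.

The columns and 1-handles labelled $j$ form a directed solid cylinder. Let $H_j$ be the concentric cylinder of half the radius, and let $c_j$ be its axis. The axis crosses the discs $\Delta_i\times0$ exactly at the centres of the sheets labelled $j$.

The manifold $\overline{U\setminus\bigcup H_j}$ consists of the pieces $\Delta_i^-\times[-1,1]$ and one cylindrical shell for each $j$. Define $\varphi$ on the former by Step 1. Define it on the $j$-th shell by reading $R_j$ around the meridian. By our choice of directions, these maps agree up to homotopy on the common annuli, so they can be glued.

**Step 3: Whitney surfaces.** Let $s,s'$ be a pair of sheets in $\Delta_i$, joined by the arc $\beta$. Their signs are opposite, so both feet of the 1-handle between them lie on the same face $\Delta_i\times\{\pm1\}$. The copy of $\beta$ on that face and an arc along the 1-handle form a circle $\omega\subset\partial U$.

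Extend $\beta$ radially to an arc $\hat\beta$ joining the centres of $s$ and $s'$. The rectangle between $\hat\beta\times0$ and that face, together with a radial strip in the 1-handle, forms an annulus $O_\omega\subset U$. One boundary circle of $O_\omega$ is $\omega$. The other consists of $\hat\beta\times0$ and the segment of $c_j$ between the two centres. The annuli are pairwise disjoint. Each meets the discs $\Delta_i\times0$ and the axes only in its second boundary circle.

The loop $\varphi(\omega)$ is freely homotopic to a word $a_{i_1}^{\pm1}\cdots a_{i_l}^{\pm1}$. Hence a disc with $l$ holes, $\Pi_\omega$, maps to $\Gamma$ with outer boundary $\varphi(\omega)$ and inner boundaries $a_{i_1}^{\pm1},\dots,a_{i_l}^{\pm1}$.

Attach $\Pi_\omega\times I$ to $U$ along $\partial\Pi_\omega\times I$ as follows. Glue the outer annulus to a neighbourhood of $\omega$ in $\partial U$. Glue the $k$-th inner annulus to $\partial\Delta_{i_k}\times(\text{a short interval})$. Choose all these annuli, for all $\omega$, to be disjoint. Identify their core circles so that $\varphi$ extends. On each annulus we are still free to reverse the $I$-direction, and we use this freedom to keep the manifold oriented.

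The result is $A$, with its map $\varphi:A_0\to\Gamma$. Every component contains some $H_j$ and so has boundary. Let
$$\nu_i=(\text{a thin collar of }\partial\Delta_i\text{ in }\Delta_i)\times[-1,1],$$
and let $x_i$ be the core of this solid torus. Then (a) holds.

**Step 4: handle cancellation.** First,
$$A\times I\searrow V:=(A_0\times I)\cup\bigcup_j\widetilde H_j,\qquad \widetilde H_j=H_j\times[\tfrac12,1].$$
Each $\widetilde H_j$ is a 4-dimensional 2-handle attached to $A_0\times I$ away from $A_0\times0$. Identify $A$ with $A\times1\subset\partial V$. Then the belt circle of $\widetilde H_j$ meets $A$ in $c_j$.

Attach a 2-handle $F_i$ to $V$ along $\nu_i$. Frame it so that the curves on $\partial\nu_i$ parallel to $\partial\Delta_i$ bound meridian discs in the new solid torus of the boundary. The part of $\Delta_i\times0$ outside $\nu_i$, capped by one such disc, is a sphere $\Sigma_i$. These spheres are disjoint. Attach 3-handles $G_i$ along them.

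The sphere $\Sigma_i$ meets the belt circle of $F_i$ transversely in one point and misses those of the other $F_k$. So the $G_i$ cancel the $F_i$, and
$$V\cup\bigcup F_i\cup\bigcup G_i\cong V\quad\text{rel }A_0\times0.\tag{1}$$

Now work in the 3-manifold $\partial(V\cup\bigcup F_i)$. Cap the $l$ inner boundary circles of $O_\omega\cup(\Pi_\omega\times\frac12)$ with disjoint meridian discs. This gives one embedded Whitney disc for each pair of sheets. These discs are pairwise disjoint, and their interiors miss the spheres $\Sigma_i$ and the belt circles of the $\widetilde H_j$.

Pushing the belt circles across the Whitney discs is an ambient isotopy that removes all paired intersection points. Apply its inverse to the spheres instead. Afterwards $\Sigma_i$ meets the belt circle of $\widetilde H_j$ transversely in exactly $\delta_{ij}$ points. The $F_i$ and the $\widetilde H_j$ are attached disjointly, so we may cancel the $G_i$ against the $\widetilde H_i$. With (1), this gives
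$$V\cong(A_0\times I)\cup\bigcup F_i\quad\text{rel }A_0\times0.$$
The right side collapses to the union of $A_0\times0$ and the discs $(x_i\times I)\cup\operatorname{core}(F_i)$. This proves (b). ∎

## 4. A 2-collapsible polyhedron in every 3-deformation class

We keep the notation of Proposition 3.1 and put $x=\bigcup x_i$.

**Lemma 4.1.** *There are a 2-polyhedron $Z$ and an embedding $(\pi,h):A\to Z\times I$ with the following properties.*

(a) *$Z=Z_0\cup B_1\cup\dots\cup B_m$, where the $B_j$ are disjoint discs with $B_j\cap Z_0=\partial B_j$.*

(b) *$\pi^{-1}(Z_0)=A_0$, and $H_j$ is embedded as a product $B_j\times I_j$, with $I_j\subset I$ an interval.*

(c) *The map $\pi:A_0\to Z_0$ is a homotopy equivalence and is injective on $x$.*

*Proof.* Add an open collar to $A$, obtaining $A^+$. Every orientable open 3-manifold has a PL immersion in $\mathbb R^3$ [W]. Let $\iota:A^+\to\mathbb R^2\times\mathbb R$ be such an immersion, and write $\iota|_A=(g,h)$. A *strand* is a connected component of a fibre of $g$. Since $\iota$ is an immersion, each strand is an arc or a point, and $h$ is injective on it.

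We adjust $\iota$ in two ways. First, widen the $H_j$ slightly to cylinders $H_j^+$, disjoint from $x$ and still with their ends on $\partial A$. By the disc theorem, we can precompose $\iota$ with a homeomorphism of $A^+$ so that each $H_j^+$ is mapped onto a small box, as a product with the $I$-direction vertical. The segments $\{y\}\times I\subset H_j$ are then whole strands.

Second, perturb $\iota$ near $x$ so that $g|_x$ has only finitely many double points. Then only finitely many subarcs of strands have both ends on $x$. On each choose a point of $\operatorname{int}A$ outside $x\cup\bigcup H_j^+$. Remove these points by drilling thin blind tunnels to them from $\partial A$, avoiding $x\cup\bigcup H_j^+$. The drilled manifold is homeomorphic to $A$ relative to that set, and we identify it with $A$. Drilling only cuts strands, so now no strand meets $x$ twice.

Let $Z$ be the space of strands and $\pi$ the quotient map. This is the Reeb space, or Stein factorisation, of the PL map $g:A\to\mathbb R^2$. It is a polyhedron of dimension at most 2, and $\pi$ is PL (see [EHP]). After rescaling $h$, the map $(\pi,h)$ embeds $A$ in $Z\times I$.

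Put $B_j=\pi(H_j)$ and $Z_0=\pi(A_0)$. The first adjustment gives (a) and (b), and the second gives injectivity on $x$. Finally, $\pi:A_0\to Z_0$ is a PL surjection with contractible fibres, hence a homotopy equivalence. ∎

**Proposition 4.2.** *Every contractible 2-polyhedron $K$ 3-deforms to a 2-polyhedron $K'$ such that $K'\times I^2$ is collapsible.*

*Proof.* **Step 1: construction of $K'$.** Choose $\psi:Z_0\to\Gamma$ with $\psi\pi\simeq\varphi$. The circles $\bar x_i=\pi(x_i)$ are disjoint and embedded. So after a homotopy, $\psi$ maps each $\bar x_i$ homeomorphically onto the circle $a_i$. Triangulate so that $\psi$ is simplicial and the $\bar x_i$ and $\partial B_j$ are subcomplexes.

Let $M\supset\Gamma$ be the mapping cylinder of $\psi$ restricted to the 1-skeleton $Z_0^{(1)}$. It has one square or triangle for each edge of $Z_0$. It collapses to the union of $\Gamma$ and the cylinder over any given subgraph.

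From each triangle $\zeta$ of $Z_0$ remove the interior of a smaller concentric triangle $\zeta^-$. Glue what is left to $M$ along $Z_0^{(1)}$, and call the result $K_0'$. Then $K_0'\searrow M$. Put
$$K'=K_0'\cup B_1\cup\dots\cup B_m.$$
This 2-polyhedron collapses to $\Gamma$ with 2-cells attached along the loops $\psi(\partial B_j)\simeq R_j$. So it 3-deforms to $K$.

**Step 2: embedding $Z\times I$.** For each $\zeta$, the image $\psi(\zeta)$ is a vertex or an edge. The part of $M$ swept out by $\partial\zeta$ is accordingly a cone, or a union of two squares and a triangle. In both cases it is an embedded disc with boundary $\partial\zeta$. Adding the annulus $\overline{\zeta\setminus\zeta^-}$ gives an embedded disc $D_\zeta\subset K_0'$ with boundary $\partial\zeta^-$.

Choose a concentric triangle $\zeta^+$ strictly between $\zeta^-$ and $\zeta$. Then $C_\zeta=\overline{\zeta^+\setminus\zeta^-}$ is a boundary collar of $D_\zeta$, and it meets no other $D_{\zeta'}$. Choose disjoint intervals $[t_\zeta,t_\zeta+1]$ with $t_\zeta>1$, all contained in an interval $J=[0,T]$. Define
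$$Y_\zeta=\bigl(C_\zeta\times[0,t_\zeta+1]\bigr)\cup\bigl(D_\zeta\times[t_\zeta,t_\zeta+1]\bigr)\subset K_0'\times J.$$
Each $Y_\zeta$ is a 3-ball, shaped like an inverted cup, and these balls are pairwise disjoint.

Let $Z_1=Z\setminus\bigcup\operatorname{int}\zeta^+$. It is a subpolyhedron of both $Z$ and $K'$. The ball $Y_\zeta$ meets $Z_1\times I$ exactly in the annulus $\partial\zeta^+\times I\subset\partial Y_\zeta$. The identity of this annulus extends to a homeomorphism $\zeta^+\times I\to Y_\zeta$. So the inclusion of $Z_1\times I$ extends to an embedding
$$Z\times I\hookrightarrow K'\times J$$
that takes $Z_0\times I$ into $K_0'\times J$.

Composing with Lemma 4.1, we regard $A$ as a subpolyhedron of $K'\times J$. Then
$$A\cap(K_0'\times J)=A_0,\qquad H_j=B_j\times I_j,$$
and $x_i$ projects homeomorphically onto $\bar x_i\subset Z_0^{(1)}\subset K_0'$.

**Step 3: the collapse.** We have
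$$\begin{aligned}
K'\times J\times I&\searrow(K'\times J\times0)\cup(A\times I)\\
&\searrow(K_0'\times J\times0)\cup(A\times I)\\
&\searrow(K_0'\times J\times0)\cup E_1\cup\dots\cup E_m.
\end{aligned}$$
The second collapse pushes in each $B_j\times J\times0$ from its ends until it reaches $H_j\times0$. The third is Proposition 3.1(b). It applies because $A\times I$ meets $K_0'\times J\times0$ exactly in $A_0\times0$.

The link $x$ is the graph of a function $\bigcup\bar x_i\to J$. Extend this function over $K_0'$, and collapse $K_0'\times J$ to its graph by Lemma 2.1(a). We are left with a copy of $K_0'$ with discs $E_i$ attached along the $\bar x_i$.

This collapses to the union of $\Gamma$, the cylinders over the $\bar x_i$, and the $E_i$. Since $\psi$ maps $\bar x_i$ homeomorphically onto $a_i$, that union is a wedge of $m$ discs, which is collapsible. ∎

## 5. Proof of Theorem A

The polyhedron $K'$ is not standard, so Theorem 2.2(c) does not apply to it. The next result closes this gap. It runs in the opposite direction to Dynnikov's reduction.

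**Proposition 5.1.** *For every contractible 2-polyhedron $K'$ there is a standard polyhedron $S$ with $S\succeq K'$.*

*Proof.* **Step 1: connected links and edges of degree at least three.** Triangulate $K'$ and fix a vertex $v$. Choose a closed edge path $w$ at $v$ that traverses each edge at least three times, and in which any two edges sharing a vertex occur consecutively at that vertex. Add a new loop $b$ at $v$, and attach a 2-cell $e$ along $w\,b\,b^{-1}b$.

In the resulting complex $K^\sharp$, every edge has degree at least three and every vertex link is connected. We claim that
$$K^\sharp\times[0,2]\searrow K'\times[0,1],\tag{2}$$
which implies $K^\sharp\succeq K'$. The argument adapts Zeeman's collapse for the dunce hat [Z].

Let $N$ be a small cone neighbourhood of $v$ in $K^\sharp$, and let $P=\overline{K^\sharp\setminus N}$. In the link $N\cap P$, the terminal end of $b$ carries a loop, coming from the corner $b\,b^{-1}$. This loop is joined to the rest of the link by a single edge $u$.

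Choose $t:P\to[1,2]$ equal to $2$ on that loop, mapping $u$ homeomorphically onto $[1,2]$, and equal to $1$ on the rest of the link and on $K'\cap P$. Lemma 2.1(a) gives
$$K^\sharp\times[0,2]\searrow(K'\times[0,1])\cup(N\times[0,2])\cup\operatorname{graph}(t).$$
The same lemma, applied to the projection onto $[1,2]$, collapses $N\times[1,2]$ to $(N\times\{1,2\})\cup\operatorname{graph}(t|_u)$.

Now $\operatorname{graph}(t|_u)$ is a free edge of the 2-cell $\operatorname{graph}(t|_{e\cap P})$. Collapse this cell. What remains is $(K'\cup N)\times[0,1]$, joined by the arc over $b\cap P$ to the cone $N\times2$. This collapses to $K'\times[0,1]$, proving (2).

**Step 2: edges of degree exactly three.** Suppose that an edge has degree $k\ge4$. Replace it by two parallel edges, attach two of the incident sides to the first and $k-2$ to the second, and fill in a bigon between them. The new edges have degrees $3$ and $k-1$, and the links stay connected.

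This operation is a 3-deformation: slide the two sides across the bigon and then collapse it. Crushing the bigon onto an edge is a PL map onto the old complex whose fibres are points and arcs. By Lemma 2.1(b), applied to the product of this map with $I^r$, the new complex is $\succeq$ the old one.

After finitely many steps we obtain $K^\flat\succeq K^\sharp$ in which every edge has degree three. Every vertex link of $K^\flat$ is a connected trivalent graph, possibly with loops and multiple edges.

**Step 3: vertices.** Consider two moves on trivalent graphs. A *flip* replaces the H-shaped neighbourhood of a non-loop edge by an H that pairs its four ends differently. A *shrink* replaces a triangle with its three legs by a tripod.

These moves reduce every connected trivalent graph to $\Theta$. Indeed, suppose that the graph has more than two vertices, and take an embedded cycle. If its length exceeds three, a flip on one of its edges shortens it by one. If its length is less than three, a flip on an edge leading to a vertex off the cycle lengthens it by one. So we can produce a triangle and shrink it. With two vertices, the graph is $\Theta$ or a dumbbell, and one flip turns the dumbbell into $\Theta$.

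A move $\Lambda\to\Lambda'$ replaces a subgraph $\Omega$ by a tree $\Omega'$ with the same ends. Define its *trace* to be the union of $\overline{\Lambda\setminus\Omega}\times I$ and the cone on
$$(\Omega\times0)\cup(\text{ends}\times I)\cup(\Omega'\times1)\cong\mathcal K_4.$$
The cone collapses to the tree $(\text{ends}\times I)\cup(\Omega'\times1)$. Hence the trace collapses to $\Lambda'\times1$.

For each vertex of $K^\flat$, stack the traces of a reduction of its link to $\Theta$, and cap off with the cone on $\Theta$. The resulting polyhedron is collapsible. Substitute it for the cone neighbourhood of the vertex. Doing so at all vertices gives a polyhedron $S$, and $S\succeq K^\flat$ by Theorem 2.2(d).

Every link in $S$ is a circle, $\Theta$ or $\mathcal K_4$. Under a move, edges of the graph persist, appear or disappear, but never merge or split. So the components of the nonsingular part of $S$ are open discs. It follows that the singular graph of $S$ is connected. This graph contains a point with link $\mathcal K_4$, because the link of $v$ in $K^\flat$ has more than two vertices. Thus $S$ is standard. ∎

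*Proof of Theorem A.* By Theorem 2.2(a), we may assume that $K$ is standard. If $K$ embeds in a 3-manifold, it is 1-collapsible by Theorem 2.2(b), and hence 2-collapsible.

Otherwise, take $K'$ from Proposition 4.2 and $S\succeq K'$ from Proposition 5.1. Then $K$ 3-deforms to $S$, so Theorem 2.2(c) gives $K\succeq S\succeq K'$. Since $K'$ is 2-collapsible, so is $K$. ∎

## 6. Proof of Theorem B

We use three intervals to put the 1-skeleton inside a collapsible subcomplex. We then give the remaining cube $I^n$ a handle decomposition that mirrors the chain complex, and collapse each simplex through its own handle.

**Lemma 6.1.** *Let $K$ be a simply connected polyhedron of dimension at most $n$, where $n\ge3$. Then $K\times I^3$ collapses to a copy of a simplicial complex $L$ of dimension at most $n$ whose 1-skeleton lies in a collapsible subcomplex $C$ of dimension at most 2.*

*Proof.* Triangulate $K$ and choose a spanning tree. Each edge outside the tree determines an embedded cycle $z_i$. Choose a disjoint union $\Delta$ of triangulated discs and a simplicial map $\delta:\Delta\to K$ that takes the boundary circles isomorphically onto the $z_i$.

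Order the vertices of $\Delta$, and let $L$ be the simplicial mapping cylinder of $\delta$. It consists of $K$ and all faces of the simplices
$$\{a_0,\dots,a_k\}\cup\delta\{a_k,\dots,a_l\},$$
where $a_0<\dots<a_l$ span a simplex of $\Delta$.

Let $\rho:L\to K$ be the simplicial retraction extending $\delta$. Write each simplex outside $K$ as $\alpha\cup\beta$, with $\varnothing\ne\alpha\in\Delta$ and $\beta\subset K$. Pair these simplices by adding or deleting the vertex $\delta(\max\alpha)$. Taking the $\alpha$ in order of decreasing dimension, this pairing gives a collapse $L\searrow K$. Paired simplices have the same image under $\rho$, so the collapse restricts to a collapse of each fibre of $\rho$ to a point.

Let $s:L\to\operatorname{cone}(\Delta)$ be the simplicial map sending $K$ to the apex. Then $(\rho,s)$ is injective: $s$ determines the barycentric coordinates at the vertices of $\Delta$, and $\rho$ then determines the others. The cone on $\Delta$ embeds in $\operatorname{int}I^3$. So $L$ embeds in $K\times\operatorname{int}I^3$ with collapsible fibres over $K$, and $K\times I^3\searrow L$ by Lemma 2.1(a).

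Choose a subgraph $G$ of $\Delta$ that contains all vertices and collapses to $\partial\Delta$. Let $C'$ be the union of $K^{(1)}$, $\Delta$ and the cylinder over $G$. It collapses to $K^{(1)}$ with discs attached along the $z_i$, and then to the spanning tree.

Every edge of $L$ outside $C'$ has the form $\{a,\delta(b)\}$ and lies in the triangle $\{a,\delta(a),\delta(b)\}$, whose other two edges are in $C'$. Adding these triangles is an expansion, and gives $C$. ∎

Theorem B follows from Lemma 6.1 and the next proposition.

**Proposition 6.2.** *Let $L$ be a contractible simplicial complex of dimension at most $n$, where $n\ge9$. Suppose that $L^{(1)}$ lies in a collapsible subcomplex $C$ of dimension at most 2. Then $L\times I^n$ is collapsible.*

*Proof.* Let $N$ be the second derived neighbourhood of $C$; it is collapsible. Put $P=\overline{L\setminus N}$ and $Q=P\cap N$.

For a simplex $\sigma\notin C$, the set $P_\sigma=P\cap\sigma$ is a ball. The set $Q_\sigma=Q\cap\sigma\subset\partial P_\sigma$ is homeomorphic to a regular neighbourhood of $C\cap\sigma$ in $\partial\sigma$. Since $C$ contains all edges, $Q_\sigma$ is a **connected** orientable manifold of dimension $\dim\sigma-1$. Orient these manifolds so that
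$$\partial[Q_\sigma]=\sum_{\tau\notin C}[\sigma:\tau]\,[Q_\tau].$$
Write $P^j=P\cap L^{(j)}$ and $Q^j=Q\cap L^{(j+1)}$.

The simplicial chain complex $\mathcal C_*$ of $(L,C)$ is acyclic. Let $\mathcal Z\subset\mathcal C_3$ be the group of cycles, let $k$ be its rank, and choose a projection $p:\mathcal C_3\to\mathcal Z$. We have an exact sequence of free abelian groups
$$0\to\mathcal C_n\to\dots\to\mathcal C_4\to\mathcal Z\to0.\tag{3}$$

**Step 1: handles in the cube.** Let $Y$ be $D^3$ with $k$ open interior balls removed. Let $J=I^{n-3}$, with centre $o$. We construct an $n$-ball $W$ and a filtration $W_2\subset\dots\subset W_{n-1}=W$ with these properties:

* $\operatorname{int}W$ contains $D^3\times J$, and $W_2$ is $Y\times J$ with an outer collar added.
* For $j\ge3$, $W_j$ is obtained from $W_{j-1}$ by attaching disjoint $j$-handles $h_\sigma$, one for each $(j+1)$-simplex $\sigma$ of $L$.
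* The assignment $h_\sigma\mapsto\sigma$ and an isomorphism $H_2(W_2)\cong\mathcal Z$ identify the complex
$$H_{n-1}(W_{n-1},W_{n-2})\to\dots\to H_3(W_3,W_2)\to H_2(W_2)$$
with (3).

Start with $W_2$ and fill in the $k$ holes with 3-handles, obtaining a ball. Since (3) splits, adding cancelling pairs of handles with indices between $3$ and $n-1$ gives a handle complex isomorphic to (3).

It remains to change bases in the groups $H_j(W_j,W_{j-1})$. Every change of basis is realised by reordering, reorienting and sliding handles. For $j\le n-2$ this is the usual handle addition lemma [RS, Chapter 6]. For $j=n-1$, slide the dual 1-handles, which are attached to a collar of the connected manifold $\partial W$. These operations do not change $W$ up to homeomorphism relative to $Y\times J$.

Each $W_j$ is $(j-1)$-connected, because the ball $W$ is obtained from it by attaching handles of index greater than $j$. Also, $W_j$ has the homotopy type of a complex of dimension at most $j$.

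**Step 2: a map $\phi:P\to W$.** Send $Q^1$ to a point of $Y\times o$. For each 3-simplex $\sigma$, map the surface $Q_\sigma$ into $Y\times o$ so that it represents $p(\sigma)\in\mathcal Z\cong\pi_2(Y)$.

We extend $\phi$ inductively over $Q^j$, for $j\ge3$, so that the following holds for every $(j+1)$-simplex $\sigma$:

$(*)$ There is a $j$-ball $d_\sigma\subset\operatorname{int}Q_\sigma$ that $\phi$ maps homeomorphically onto the core of $h_\sigma$, preserving orientation, and $\phi(Q_\sigma\setminus\operatorname{int}d_\sigma)\subset W_{j-1}$.

Choose any such ball and define $\phi$ on it as required. We claim that $\phi_*[\partial Q_\sigma]=\phi_*[\partial d_\sigma]$ in $H_{j-1}(W_{j-1})$. For $j=3$, both classes equal $p(\partial\sigma)=\partial\sigma$. For $j>3$, both have image $\partial\sigma$ under the injection
$$H_{j-1}(W_{j-1})\to H_{j-1}(W_{j-1},W_{j-2}).$$

The manifold $Q'=Q_\sigma\setminus\operatorname{int}d_\sigma$ is connected, oriented and $j$-dimensional, and $W_{j-1}$ is $(j-2)$-connected. So the only obstruction to extending $\phi|_{\partial Q'}$ to a map $Q'\to W_{j-1}$ lies in
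$$H^j\bigl(Q',\partial Q';\pi_{j-1}(W_{j-1})\bigr)\cong H_{j-1}(W_{j-1}).$$
It equals $\phi_*[\partial Q']$, which is zero by the claim. This establishes $(*)$.

Finally, extend $\phi$ over $P^3$ with values in $D^3\times o$, and then over $P$ with values in $W$. All these extensions can be taken PL.

**Step 3: collapsing the high-dimensional cells.** Regard the graph of $\phi|_{P^3}$ as a subpolyhedron $T$ of $L\times D^3$. For $2\le j\le n-1$, put
$$X_j=(N\times W_j)\cup\operatorname{graph}(\phi|_{P^{j+1}})\cup(T\times J)\subset L\times W.$$
Each fibre of $X_{n-1}$ over $L$ is all of $W$, a point, or a cube in $\operatorname{int}W$. So $L\times W\searrow X_{n-1}$ by Lemma 2.1(a).

We show that $X_j\searrow X_{j-1}$ for $j\ge3$. Let $\sigma$ be a $(j+1)$-simplex, and write $h_\sigma=D^j\times D^{n-j}$. By $(*)$, the rest of $X_j$ meets $N\times h_\sigma$ exactly in
$$(N\times\partial D^j\times D^{n-j})\cup\operatorname{graph}(\phi|_{d_\sigma}).\tag{4}$$
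Over each interior point of $D^j$, the set (4) contains exactly one point of the collapsible fibre $N\times D^{n-j}$. By Lemma 2.1(a), $N\times h_\sigma$ collapses to (4).

After this collapse, $\operatorname{graph}(\phi|_{d_\sigma})$ is a free face of the ball $\operatorname{graph}(\phi|_{P_\sigma})$, and we collapse that ball. Doing so for every $\sigma$ leaves $X_{j-1}$.

**Step 4: the remainder.** Since $W_2\searrow Y\times J$, we now have
$$L\times W\searrow X_2\searrow R\times J,\qquad R=(N\times Y)\cup T.$$
In particular, $R$ is contractible.

Collapse $N\times Y$ simplicially towards $\{\mathrm{pt}\}\times Y$, in order of decreasing dimension, and stop when no simplex of dimension greater than 3 remains. Only simplices of dimension at least 3 have been removed. The polyhedron $T$ has dimension at most 3 and meets $N\times Y$ in dimension at most 2. So this collapse takes $R$ to a contractible polyhedron $R'$ of dimension at most 3.

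Cohen's bound $q(3)\le6$ [C2] and the inequality $\dim J=n-3\ge6$ show that $R'\times J$ is collapsible. Hence so is $L\times W\cong L\times I^n$. ∎

## References

[BCC] I. Berstein, M. Cohen, R. Connelly, *Contractible, non-collapsible products with cubes*, Topology 17 (1978), 183–187.

[C1] M. M. Cohen, *Simplicial structures and transverse cellularity*, Ann. of Math. 85 (1967), 218–245.

[C2] M. M. Cohen, *Dimension estimates in collapsing $X\times I^q$*, Topology 14 (1975), 253–256.

[D] I. Dynnikov, *On Zeeman's collapsibility conjecture for non-standard polyhedra*, arXiv:2608.23331 (2026).

[EHP] H. Edelsbrunner, J. Harer, A. Patel, *Reeb spaces of piecewise linear mappings*, Proc. 24th Symposium on Computational Geometry (2008), 242–250.

[GR] D. Gillman, D. Rolfsen, *The Zeeman conjecture for standard spines is equivalent to the Poincaré conjecture*, Topology 22 (1983), 315–323.

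[HMS] C. Hog-Angeloni, W. Metzler, A. Sieradski (eds.), *Two-Dimensional Homotopy and Combinatorial Group Theory*, LMS Lecture Note Series 197, 1993.

[KM] R. Kreher, W. Metzler, *Simpliziale Transformationen von Polyedern und die Zeeman-Vermutung*, Topology 22 (1983), 19–26.

[M] S. V. Matveev, *The Zeeman conjecture for nonthickenable special polyhedra is equivalent to the Andrews–Curtis conjecture*, Siberian Math. J. 28 (1987), 917–928.

[MT] J. Morgan, G. Tian, *Ricci Flow and the Poincaré Conjecture*, Clay Mathematics Monographs 3, 2007.

[RS] C. P. Rourke, B. J. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.

[W] J. H. C. Whitehead, *The immersion of an open 3-manifold in Euclidean 3-space*, Proc. London Math. Soc. 11 (1961), 81–90.

[Z] E. C. Zeeman, *On the dunce hat*, Topology 2 (1964), 341–358.
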